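\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\GL}{\mathbb{GL}}
\newcommand{\An}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\WW}{\mathbb W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\JJ}{\mathbf J}
\newcommand{\dd}{\mathsf d}
\newcommand{\ein}{\eta_{\mathrm{in}}}
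\newcommand{\eout}{\eta_{\mathrm{out}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title{Fluctuations of the Eigenvalues of Brownian Motions on $\GL_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem for the eigenvalues of the unitarily invariant Brownian motions on $\GL_N$, including the degenerate ones. It holds jointly at any finite set of times, for all test functions with two derivatives in $L^q$ for some $q>1$, and their supports may cross the edge of the spectrum. The limit is a logarithmically correlated Gaussian field, whose covariance we compute in closed form. This extends the theorem of C\'ebron and Kemp beyond trace polynomials, and gives the fluctuations in the law of large numbers of Brailovskaya, Cook, Kemp and Parraud.
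\end{abstract}

\tableofcontents

\section{Introduction}

We study how the eigenvalues of a Brownian motion on $\GL_N=\mathrm{GL}(N,\C)$ fluctuate when $N$ is large.

Let $W^{(1)},W^{(2)}$ be independent Hermitian Brownian motions in $\M_N$, with entries of variance $t/N$. Put $W=e^{i\vartheta}(\cos\vartheta'\,W^{(1)}+i\sin\vartheta'\,W^{(2)})$ and $\zeta=e^{2i\vartheta}\cos2\vartheta'$, so that $\zeta$ is an arbitrary point of the closed unit disk. Our process is the solution of
\begin{equation}\label{e.SDE}
dB_t=B_t\,dW_t+\tfrac{\zeta}{2}B_t\,dt,\qquad B_0=I_N .
\end{equation}
The standard Brownian motion on $\GL_N$ has $\zeta=0$. The $(r,s)$-Brownian motion of \cite{CK} is $B_{(r+s)t}$ with $\zeta=\frac{s-r}{s+r}$. The value $\zeta=-1$ gives the unitary Brownian motion; we exclude it, and write $\kappa=1+\zeta\ne0$. The results closest to ours are the following.
\begin{itemize}
\item For $\zeta=-1$, L\'evy and Ma\"ida \cite{LM} proved a central limit theorem for $\Tr f(B_T)$, with $f$ a smooth function on the circle.
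\item For $-1<\zeta<1$, C\'ebron and Kemp \cite{CK} proved the following. If $Q$ ranges over a finite set of trace polynomials (polynomials in normalized traces of words in the $B_t$ and $B_t^*$, at finitely many times), then the variables $N(Q-\E Q)$ converge jointly in distribution to a centered Gaussian vector.
\item Banna, Capitaine and C\'ebron \cite{BCC} proved strong convergence, and variance bounds for smooth functions of self-adjoint polynomials.
\item Brailovskaya, Cook, Kemp and Parraud \cite{BCKP} proved that the empirical eigenvalue distribution of $B_T$ converges. The limit is the Brown measure computed in \cite{DHK,HH}.
\end{itemize}
Since $B_T$ is not normal, trace polynomials capture its eigenvalues $\lambda_i(B_T)$ only through harmonic test functions. For a general $f$, the statistic
\[
X_f(T)=\sum_{i=1}^N f(\lambda_i(B_T))-\E\sum_{i=1}^N f(\lambda_i(B_T))
\]
is known from \cite{BCKP} to be $o(N)$. We show that it is of order one and asymptotically Gaussian. Call $f$ a \emph{test function} if it is real, has compact support in $\C\setminus\{0\}$, and lies in the Sobolev space $W^{2,q}(\C)$ for some $q>1$. The following is a summary of our main result, Theorem \ref{main}.

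\begin{theorem}\label{t.summ}
Let $|\zeta|\le1$, $\zeta\neq-1$. For any test functions $f_1,\dots,f_n$ and times $T_1,\dots,T_n>0$, the vector $(X_{f_j}(T_j))_{j\le n}$ converges in distribution, together with its covariance matrix, to a centered Gaussian vector. If $-1<\zeta<1$, this vector and the fluctuations $N(Q-\E Q)$ of any finite set of trace polynomials converge jointly to a Gaussian vector.
\end{theorem}

\begin{remark}
The support condition costs nothing: by Lemma \ref{l.norms}, all eigenvalues lie in a fixed annulus, except with exponentially small probability. Two limitations are real. For the Ginibre ensemble one derivative of $f$ suffices \cite{RV}, and we do not know whether it does here. We also treat only the initial condition $I_N$, while \cite{BCKP} allows general ones.
\end{remark}

The covariance is explicit. Set
\[
\Phi_T(g)=\frac{2g+1}{2g-1}\,e^{-Tg},\qquad \Omega_T=\{g\colon \Re g>0,\ |\Phi_T(g)|>1\}.
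\]
We will see that almost every $z\ne0$ has exactly one representation of one of the forms
\begin{align*}
z&=\Phi_T(g)\,e^{T\kappa g},&& g\in\Omega_T\cup(-\Omega_T)&&\text{($z$ is \emph{outside})},\\
z&=\Phi_T(g)\,e^{T\kappa(a+i\Im g)},&& g\in\partial\Omega_T,\ -\Re g<a<\Re g&&\text{($z$ is \emph{inside})}.
\end{align*}
The inside points form the region found in \cite{DHK,HH}, which is foliated by the spiral arcs $g=\text{const}$.

\begin{theorem}\label{t.cov}
Write $g,g'$ for the parameters of $z,w$. Then
\[
\lim_{N\to\infty}\E[X_{f_1}(T)X_{f_2}(T)]=-\frac1{16\pi^2}\iint\Delta f_1(z)\Delta f_2(w)\,
\log\left|\frac{(z-w)\big(1-\Phi_T(g)\overline{\Phi_T(g')}\big)}{(g-g')(g+\overline{g'})}\right|^2 d^2z\,d^2w .
\]
\end{theorem}

The factor $z-w$ contributes $\frac1{4\pi}\int\nabla f_1\cdot\nabla f_2$, the covariance of the Gaussian free field. The rest of the kernel is constant along the spiral arcs. Theorem \ref{main} also gives the covariance at unequal times.

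For matrices with independent entries, theorems of this kind are due to Rider and Vir\'ag \cite{RV}, to Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES} and, for additive dynamics, to Bourgade, Cipolloni and Huang \cite{BCH}. From \cite{CES} we take the division of Girko's formula into three ranges of singular values, and the idea that overlaps of singular vectors govern the range near $1/N$. In \cite{CES,BCH} that range is treated by coupling Dyson Brownian motions. The singular values of $B_t-z$ do not evolve autonomously, and we use the Clark--Ocone formula instead. The overlap bounds and the Wegner estimate that we need are weak analogs of results of \cite{CEHS,CEX,EJ} for independent entries. Our local law uses the method of characteristics \cite{AL,HL,SW}, and the characteristics are a matrix form of those of \cite{DHK,HH}. All these estimates are proved below.

Section \ref{s.back} introduces a doubled resolvent and its characteristics. Section \ref{s.local} proves the local law. Section \ref{s.main} states and proves the main theorem, and Section \ref{s.cov} computes the covariance. Appendix \ref{s.app} contains the geometry of the characteristics.

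\section{Background}\label{s.back}

We write $\tr=\frac1N\Tr$ on $\M_N$. On $\M_{2k}\otimes\M_N$, $\tr$ is the normalized partial trace, with values in $\M_{2k}$. The operator norm is $\|A\|$, and $\|A\|_p=(\frac1N\Tr|A|^p)^{1/p}$. Also $\Re A=\frac12(A+A^*)$ and $A^{-*}=(A^*)^{-1}$.

Fix a compact annulus $\An\subset\C\setminus\{0\}$ containing the supports of the test functions. Constants $c,C>0$ may depend on $\zeta$, $\An$, $q$ and the times. We write $X\prec Y$, or $X=O_\prec(Y)$, if $(\E\|X\|^n)^{1/n}\le C_{\eps,n}N^\eps Y$ for all $\eps>0$ and $n\geq1$, uniformly in the parameters. An event is \emph{overwhelming} if its complement has probability $O(N^{-n})$ for all $n$. We discard such complements without comment when the variables involved are polynomially bounded.

\subsection{Brownian motions on $\GL_N$}

Let $(\cF_t)$ be the filtration of $W$. The It\^o rules are
\[
dW\,A\,dW^*=dW^*A\,dW=\tr A\,dt,\qquad dW\,A\,dW=\zeta\tr A\,dt .
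\]
They give $dB^{-1}=-dW\,B^{-1}+\frac\zeta2B^{-1}dt$ and $\det B_t=e^{\Tr W_t}$. For adapted $A$, the martingale $\int\Tr(A\,dW)$ has bracket with its conjugate equal to $\int\|A\|_2^2\,dt$.

\begin{lemma}\label{l.norms}
Let $\beta=\sup_{t\le T}\max(\|B_t\|,\|B_t^{-1}\|)$ and $\Xi=\int_0^TB_t\,dW_t\,B_t^{-1}$. Then $\P(\beta>x)\le e^{-cN\log^2x}$ for $x\ge C$, and $\E\|\Xi\|^2\le C$.
\end{lemma}
\begin{proof}
For a unit vector $\mathbf u$, the processes $\log|B_t^*\mathbf u|^2$ and $\log|B_t^{-1}\mathbf u|^2$ have bounded drift and bracket at most $4t/N$. The exponential martingale inequality and a net of size $C^N$ give the first claim. For unit vectors $\mathbf u,\mathbf v$, the bracket of $\langle\mathbf u,\Xi\mathbf v\rangle$ is at most $T\beta^4/N$. The same argument gives $\P(\|\Xi\|>x^3,\beta\le x)\le e^{-cNx^2}$ for $x\ge C$.
\end{proof}

Let $F$ be a smooth real function on $\M_N$ with polynomially bounded derivatives, and define $\nabla F$ by $dF=2\Re\Tr(\nabla F\,dB)$. The increment $B_t^{-1}B_T$ is independent of $\cF_t$. It\^o's formula for $\E[F(B_T)|\cF_t]$ therefore gives the Clark--Ocone formula
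\[
F(B_T)-\E F(B_T)=2\Re\int_0^T\Tr(B_t^{-1}G_tB_t\,dW_t),\qquad G_t=\E[B_T\nabla F(B_T)\,|\,\cF_t].
\]
Consequently
\begin{equation}\label{e.CO}
\Var F(B_T)\le4\int_0^T\E\|B_t^{-1}G_tB_t\|_2^2\,dt\le4T\,\E\big[\beta^6\|\nabla F(B_T)\|_2^2\big].
\end{equation}

\subsection{Hermitization}

For $Y=B-z$ and $\eta\ge0$, set
\begin{gather*}
H=Y^*Y+\eta^2,\qquad\tilde H=YY^*+\eta^2,\qquad L_z^\eta=\log\det H,\\
R^\eta=H^{-1}Y^*=\nabla L_z^\eta,\qquad P^\eta=\eta^2H^{-1},\qquad\tilde P^\eta=\eta^2\tilde H^{-1}.
\end{gather*}
Unless stated otherwise, $B=B_T$. We write $Y=\sum\sigma_i\mathbf u_i\mathbf v_i^*$ for the singular value decomposition, and $p_i=\eta^2/(\sigma_i^2+\eta^2)$. Both $P^\eta$ and $\tilde P^\eta$ increase with $\eta$. Girko's formula reads
\begin{equation}\label{e.Girko}
X_f(T)=\int\varphi(z)\,(L_z^0-\E L_z^0)\,d^2z,\qquad\varphi=\frac{\Delta f}{4\pi}\in L^q,\qquad\int\varphi=0 .
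\end{equation}

\subsection{The doubled resolvent}

Let $k\in\{1,2\}$, and view $\M_{2k}$ as $k\times k$ arrays of $2\times2$ blocks. Let $E_1,E_2,J$ be block diagonal, with blocks $\diag(1,0)$, $\diag(0,1)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Put
\[
\BB=E_1\otimes B+E_2\otimes B^{-*},\qquad\WW=E_1\otimes W-E_2\otimes W^* .
\]
Then $\BB^*J\BB=J$, $d\BB=\BB(d\WW+\frac12\cS[1]dt)$ and $d\WW\,A\,d\WW=\cS[\tr A]\,dt$, where
\[
\cS[m]=\sum_{i,j}S_{ij}E_imE_j=\cD[m]-m,\qquad S=\mat{\zeta}{-1}{-1}{\bar\zeta},\qquad\cD[m]=\kappa E_1mE_1+\bar\kappa E_2mE_2 .
\]
Let $Z\in\M_{2k}$ be invertible, with $\Pi(Z):=Z^*JZ-J>0$. Then $Z-\BB$ is invertible, since a null vector $x$ would have $\langle x,\Pi(Z)x\rangle=0$. We set
\begin{gather*}
\cR=(Z-\BB)^{-1},\qquad\Gamma=\BB\cR+\tfrac12=Z\cR-\tfrac12,\\
\cL=Z\cR\BB=\BB\cR Z=Z\cR Z-Z,\qquad m=\tr(\cR\BB)+\tfrac12=Z^{-1}(\tr\Gamma)Z .
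\end{gather*}
Since $2\Gamma=(Z+\BB)\cR=\cL(\BB^{-1}+Z^{-1})$ and $\cL^{-1}=\BB^{-1}-Z^{-1}$, we have the Ward identities
\begin{equation}\label{e.Ward}
2\Re(J\Gamma)=\cR^*\Pi(Z)\cR,\qquad2\Re(\Gamma J)=\cL\,\Pi'(Z)\cL^*,\qquad\Pi'(Z):=J-Z^{-1}JZ^{-*}.
\end{equation}
In particular, if $\|Z\|\le C$ and $\Pi(Z)\ge\lambda>0$, then
\begin{equation}\label{e.apriori}
\|\cR\|+\|\cL\|\le C/\lambda,\qquad\|\cR\|_2^2\le C\lambda^{-1}\|\Re(J\tr\Gamma)\|,\qquad\|\cL\|_2\le C(1+\|\cR\|_2).
\end{equation}

\begin{lemma}\label{l.Ito}
Let $Z_t$ be adapted, with $\Pi(Z_t)>0$ and $\dot Z_t=Z_t\cS[n_t]$ for some continuous $n_t$. Then
\begin{align}
d\Gamma&=\cL\,(d\WW+\cS[m-n]\,dt)\,\cR,\label{e.dGamma}\\
d\log\det(Z-\BB)&=-\Tr(\cR\BB\,d\WW)+\tfrac N2\Tr\big((n+\tfrac12)\cS[n+\tfrac12]-(m-n)\cS[m-n]\big)dt.\label{e.dlog}
\end{align}
\end{lemma}
\begin{proof}
It\^o's formula gives $d\cR=\cR\BB(d\WW+\cS[m]dt)\cR-\cR Z\cS[n]\cR\,dt$. Multiply by $Z$, add $\dot Z\cR\,dt$, and use $1-\cR Z=-\cR\BB$ to get \eqref{e.dGamma}. The drift in \eqref{e.dlog} is $N\Tr\big((m+\frac12)\cS[n]-\frac12(m-\frac12)\cS[m+\frac12]\big)$. This has the stated form because $\Tr(m\cS[n])$ is symmetric in $m$ and $n$.
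\end{proof}

Now take $k=1$, and use the coordinates $z_1=\det Z/Z_{22}$, $z_2=1/Z_{22}$, $b_1=Z_{12}/Z_{22}$, $b_2=Z_{21}/Z_{22}$. Then
\[
Z-\BB=\mat{1}{b_1}{0}{1}\mat{z_1-B}{b_1}{Z_{21}}{Z_{22}(B^*-z_2)}\mat{1}{0}{0}{B^{-*}}.
\]
When $z_1=\bar z_2=z$ and $b_1b_2=\eta^2$, this factorization yields
\begin{equation}\label{e.blocks}
\det(Z-\BB)\det B^*=(-Z_{22})^N\det H,\qquad\Gamma_{12}=b_1BH^{-1}B^*,\qquad\Gamma_{21}=b_2\tilde H^{-1},
\end{equation}
and $\Gamma_{11}=\frac12-BR^\eta$.

\subsection{Characteristics and labels}

For $M\in\M_{2k}$ with $M\pm\frac12$ invertible, the \emph{characteristic} of $M$ is
\[
Z_t=F_t(M):=\Phi_t(M)\,e^{t\cD[M]},\qquad\bar m_t:=Z_t^{-1}MZ_t=e^{-t\cD[M]}Me^{t\cD[M]}.
\]
Since $\cD[\bar m_t]=\cD[M]$, it solves
\begin{equation}\label{e.ODE}
\dot Z_t=Z_t\,\cS[\bar m_t].
\end{equation}
At time $0$ we have $\BB=1$ and $\Gamma=M$.

We use a theorem of Biane \cite[Section 4.2]{Biane}: $\Phi_T$ maps the bounded domain $\Omega_T$ conformally onto $\{|y|>1\}\cup\{\infty\}$, and extends to a homeomorphism of the closures. A \emph{$T$-label} is a matrix
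\[
M=\mat{\gamma}{v}{v}{-\bar\gamma},\qquad\gamma=a+i\mu,\qquad(a,v)=h(\cos\alpha,\sin\alpha),\qquad h\ge0,\quad\alpha\in[0,\pi],
\]
for which $g=h+i\mu$ lies in $\overline{\Omega_T}\setminus\{\frac12\}$. Its eigenvalues are $g$ and $-\bar g$, and $\Re(JM)=v$. Write $\Phi_T(g)=e^{\ell+i\phi}$, so that $\ell\geq 0$ and $\Phi_T(-\bar g)=e^{-\ell+i\phi}$. Then $Z_T=e^{i\phi}VU$, where $U=\diag(e^{T\kappa\gamma},e^{-T\bar\kappa\bar\gamma})$ and
\[
V=\mat{c_+}{s}{s}{c_-},\qquad c_\pm=\cosh\ell\pm\sinh\ell\cos\alpha,\qquad s=\sinh\ell\sin\alpha .
\]
Hence \eqref{e.blocks} applies to $Z_T$, with
\begin{equation}\label{e.zeta}
z=e^{i\phi+T\kappa\gamma}/c_-,\qquad\eta=|z|s,\qquad b_1=s/c_-,\qquad b_2=|e^{T\kappa\gamma}|^2s/c_- .
\end{equation}
We call $M$ a label of $(z,\eta)$. For $t\le T$ the same formulas hold with $t$ in place of $T$ and $\ell+(T-t)h$ in place of $\ell$; they define a point $(z_t,\eta_t)$.

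From now on we only consider labels with $z\in\An$ and $\eta\le1$. By \eqref{e.zeta} and $\det V=1$, $\ell$ is then bounded. So $M$, $(M\pm\frac12)^{-1}$ and $Z_t^{\pm1}$ are bounded, and $\ell\le Ch$. Since $U^*JU=J$ and $VJV=J+2sV$, we have $\Pi(Z_T)=2sU^*VU$ and $\Pi'(Z_T)=2sU^{-1}V^{-1}U^{-*}$. Thus, along the characteristic,
\begin{equation}\label{e.sizes}
\Pi(Z_t)\asymp\Pi'(Z_t)\asymp b_1\asymp b_2\asymp\eta_t\asymp\eta+(T-t)v,\qquad\eta\le Cv .
\end{equation}
With \eqref{e.Ward} this gives, for all $\xi\in\M_2$ and $x\in\C^{2N}$,
\begin{equation}\label{e.drift}
|\langle x,J\cL\xi\cR x\rangle|\le C\eta_t^{-1}\|\xi\|\,\Re\langle x,J\Gamma x\rangle .
\end{equation}

If $\eta=0$, then $\Phi_T(M)=\diag(y,1/\bar y)$ for some $y$, and $z=ye^{T\kappa\gamma}$. Put $\dd=\ell+v$, which measures the distance to the edge. If $\dd>0$, then either $\ell=0$ and $z$ is inside, or $v=0$ and $z$ is outside. The next lemma is proved in Appendix \ref{s.app}.

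\begin{lemma}\label{l.geom}
\begin{enumerate}
\item[(1)] For $\eta\in(0,1]$, the point $(z,\eta)$ has a unique label $M_T(z,\eta)$, which is continuous in $(z,\eta)$.
\item[(2)] For almost every $z$, the point $(z,0)$ has a unique label $M_T(z,0)$, and $\dd=\dd(z)>0$. At this label, the differential of $(a,\mu,v)\mapsto(z,\eta)$ has an inverse of norm at most $C\dd^{-C}$. The map $\eta\mapsto M_T(z,\eta)$ extends to a bounded holomorphic function on $\{|\eta|<c\dd^C\}$. In particular $\|M_T(z,\eta)-M_T(z,0)\|\le C\dd^{-C}\eta$.
\item[(3)] Let $\dd(z,w)=|z-w|\,|1-y(z)\overline{y(w)}|$. The sets $\{\dd(z)\le\eps\}\subset\An$ and $\{\dd(z,w)\le\eps\}\subset\An^2$ have measure at most $C\eps^c$.
\end{enumerate}
\end{lemma}

\section{The Local Law}\label{s.local}

\subsection{One characteristic}

Let $0<\rho\le C\nu\le C^2$ and $\Lambda\ge1$, with $N\rho\nu\ge N^{c'}\Lambda^{10}$ for some fixed $c'>0$. Put $\rho_t=\rho+(T-t)\nu$. Call $M\in\M_{2k}$ \emph{$(\rho,\nu,\Lambda)$-admissible} if $M$ and $(M\pm\frac12)^{-1}$ are bounded by $C$, and
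\[
\Re(JM)\le\Lambda\nu,\qquad\Pi(Z_t)\ge\rho_t/\Lambda\quad(0\le t\le T).
\]

\begin{proposition}\label{p.local}
Along the characteristic of an admissible $M$, for $t_1\le t\le T$:
\begin{enumerate}
\item[(a)] $\tr\Gamma_t-M\prec\Lambda^C/(N\rho_t)$, and $\|\cR_t\|_2^2+\|\cL_t\|_2^2\prec\Lambda^C\nu/\rho_t$.
\item[(b)] With $\mathsf s(M)=\log|\det(Z_0-1)|+\frac12\Re\int_0^T\Tr\big((\bar m_t+\frac12)\cS[\bar m_t+\frac12]\big)dt$,
\[
\log|\det(Z_T-\BB_T)|=N\mathsf s(M)-\Re\int_0^T\Tr(\cR\BB\,d\WW)+O_\prec\Big(\frac{\Lambda^C}{N\rho\nu}\Big).
\]
\item[(c)] If $A\in\M_N$ is $\cF_{t_1}$-measurable and $\|A\|\le1$, then $\tr(A\Gamma_t)-\tr(A\Gamma_{t_1})\prec\Lambda^C/(N\rho_t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde Z$ be the random solution of $\dot{\tilde Z}=\tilde Z\cS[m_t(\tilde Z)]$ with $\tilde Z_0=Z_0$, and put $\Delta_t=\tr\Gamma_t(\tilde Z_t)-M$. Stop at the first time when $\|\tilde Z_t-Z_t\|=c\rho_t/\Lambda$ or $\|\Delta_t\|=\nu$, where $c$ is small. Until then $\Pi(\tilde Z_t)\ge\rho_t/2\Lambda$. So \eqref{e.apriori} gives, at $\tilde Z_t$,
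\[
\|\cR\|+\|\cL\|\le C\Lambda/\rho_t,\qquad\|\cR\|_2^2+\|\cL\|_2^2\le C\Lambda^2\nu/\rho_t .
\]
By \eqref{e.dGamma}, $\Delta$ is a martingale starting at $0$, and its bracket at time $t$ is at most
\[
\frac{C}{N^2}\int_0^t\frac{\Lambda^4\nu}{\rho_u^3}\,du\le\frac{C\Lambda^4}{(N\rho_t)^2}.
\]
Apply the exponential martingale inequality at dyadic values of $\rho_t$. With overwhelming probability, $\|\Delta_t\|\le N^\eps\Lambda^2/(N\rho_t)$ for all $t$ up to the stopping time.

Both $Z$ and $\tilde Z$ solve $\dot Z=Z\cS[Z^{-1}M'Z]$, with $M'=M$ and $M'=M+\Delta_t$ respectively. Gronwall's lemma gives
\[
\|\tilde Z_t-Z_t\|\le C\int_0^t\|\Delta_u\|\,du\le\frac{CN^\eps\Lambda^2\log N}{N\nu}.
\]
For small $\eps$, these two bounds show that the stopping time is not reached. Finally,
\[
\Gamma(Z_t)-\Gamma(\tilde Z_t)=\BB\cR(Z_t)(\tilde Z_t-Z_t)\cR(\tilde Z_t),
\]
and $\|\cR(Z_t)\|_2\le2\|\cR(\tilde Z_t)\|_2$ by a Neumann series. The partial trace of this difference is therefore at most $CN^\eps\Lambda^4\log N/(N\rho_t)$. This proves (a).

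For (b) and (c), use Lemma \ref{l.Ito} along $Z_t$, with $n=\bar m$. By (a), $m_t-\bar m_t\prec\Lambda^C/(N\rho_t)$. Part (b) follows from $\int_0^T\rho_t^{-2}dt\le1/(\rho\nu)$. In (c), the martingale part is bounded as above, and the drift at time $u$ is $O_\prec(\Lambda^C\nu/(N\rho_u^2))$.
\end{proof}

\begin{remark}\label{r.Cauchy}
Every matrix within $c\rho_t/\Lambda$ of $M$ is $(\rho_t,\nu,2\Lambda)$-admissible on $[0,t]$. The differences estimated in (a) and (c) are holomorphic in $M$, and the expected error in (b) is pluriharmonic. By Cauchy's formula and Minkowski's inequality, these estimates may be differentiated in $M$, at the cost of a factor $\Lambda/\rho_t$ for each derivative. For (b), take $t=T$.
\end{remark}

For an admissible label of $(z,\eta)$, combine (b) with \eqref{e.blocks} and $\det B=e^{\Tr W}$ to get
\begin{equation}\label{e.mart}
L_z^\eta=N\big(\mathsf s(M)+\log|z|\big)+\cM_T+O_\prec\Big(\frac{\Lambda^C}{N\rho\nu}\Big),\qquad\cM_t=-\int_0^t\Tr\big((\cR\BB+E_2)\,d\WW\big).
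\end{equation}
Here $\cM$ is real, being the martingale part of $\log\det H$ along $(z_t,\eta_t)$.

\begin{corollary}\label{c.rigid}
Uniformly in $z\in\An$ and $\eta\in[N^{-2},1]$, we have $L_z^\eta-\E L_z^\eta\prec1$ and $\Tr P^\eta\prec1+N\eta$.
\end{corollary}
\begin{proof}
Fix a small $\eps>0$. Let $\eta_*$ be the largest solution in $(0,1]$ of $N\eta\,v(z,\eta)=N^\eps$, which exists by Lemma \ref{l.geom}(1) and \eqref{e.sizes}. For $\eta\ge\eta_*$, the label is $(\eta,v,C)$-admissible. Then $\langle\cM\rangle_T\prec\int_0^Tv\rho_t^{-1}dt\le C\log N$, and $\Tr P^\eta\asymp N\eta\tr\Gamma_{21}\prec N\eta v$. For $\eta<\eta_*$, we have $\Tr P^\eta\le\Tr P^{\eta_*}\prec N^\eps$ and $0\le L^{\eta_*}_z-L^\eta_z\le C\log N\,\Tr P^{\eta_*}$. Since $\eps$ is arbitrary, both claims follow.
\end{proof}

\subsection{Two characteristics}

Let $M$ be a $T$-label and $M'$ a $T'$-label, with $T\le T'$. Primes will indicate objects attached to $M'$. Define a linear map $\JJ_t=\JJ_t(M,M')$ on $\M_2$ by
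\[
F_t\mat{M}{\theta}{0}{M'}=\mat{Z_t}{\JJ_t\theta}{0}{Z_t'}.
\]
It is bounded, and Lipschitz in $(t,M,M')$. The upper right block of the corresponding resolvent is $-\cR(\JJ_t\theta)\cR'$. Suppose that $M$ and $M'$ are $(\rho,1,\Lambda)$-admissible on $[0,T]$. Differentiating Proposition \ref{p.local}(a) in $\theta$ gives
\begin{equation}\label{e.two}
-\tr\big(\BB\cR(\JJ_t\theta)\cR'\big)=\theta+O_\prec\Big(\frac{\Lambda^C\|\theta\|}{N\rho_t^2}\Big).
\end{equation}
In Section \ref{s.cov} we deduce the following deterministic lemma from \eqref{e.two}.

\begin{lemma}\label{l.Jac}
Let $\varsigma_t$ be the least singular value of $\JJ_t$. Then $\inf_{t\le T}\varsigma_t\ge c\max(\varsigma_T,\,T'-T+\eta')$. If $T=T'$ and $M,M'$ are the labels of $(z,0)$ and $(w,0)$, then
\begin{equation}\label{e.det}
|\det\JJ_T|\;|g-g'|^2\,|g+\overline{g'}|^2=\frac{|z-w|^2\,|1-y\overline{y'}|^2}{|zwyy'|}.
\end{equation}
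In particular $\varsigma_T\ge c|\det\JJ_T|\ge c\,\dd(z,w)^2$ in that case.
\end{lemma}

\begin{lemma}\label{l.bracket}
There are bounded Lipschitz functions $\mathsf b,\mathsf b'$ of one label such that, for $(\rho,1,\Lambda)$-admissible $M$ and $M'$,
\[
\langle\cM,\cM'\rangle_T=-\log|\det\JJ_T|+\mathsf b(M)+\mathsf b'(M')+O_\prec\Big(\frac{\Lambda^C}{N\rho\,\inf_t\varsigma_t}\Big).
\]
\end{lemma}
\begin{proof}
Let $\mathbf m_t\theta$ be the upper right block of $\bar m_t$ for the triangular matrix above. By \eqref{e.ODE},
\[
\dot\JJ_t\theta=(\JJ_t\theta)\cS[\bar m_t']+Z_t\cS[\mathbf m_t\theta].
\]
As in \eqref{e.two}, and with the same error, $\mathbf m_t\theta$ equals $-\tr(\cR(\JJ_t\theta)\cR'\BB)$. Substitute $\theta=\JJ_t^{-1}\xi$, and take the trace of the resulting map of $\xi\in\M_2$:
\[
\frac{d}{dt}\log\det\JJ_t=2\Tr\cS[\bar m_t']-\sum_{i,j}S_{ij}\tr\big((\cR Z)_{ii}(\cR'\BB)_{jj}\big)+O_\prec\Big(\frac{\Lambda^C}{N\rho_t^2\varsigma_t}\Big).
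\]
On the other hand,
\[
\frac d{dt}\langle\cM,\cM'\rangle_t=\sum_{i,j}S_{ij}\tr\big((\cR\BB+E_2)_{ii}(\cR'\BB+E_2)_{jj}\big).
\]
Since $\cR Z=\cR\BB+1$, the two sums differ by an affine function of $m_t$ plus an affine function of $m_t'$. Replace $m_t,m_t'$ by $\bar m_t,\bar m_t'$, integrate, and take real parts. The initial value $\det\JJ_0=\det(M-\frac12)^{-2}\det(M'-\frac12)^{-2}$ is absorbed into $\mathsf b$ and $\mathsf b'$.
\end{proof}

\section{Gaussian Fluctuations}\label{s.main}

\subsection{Main theorem}

For $T\le T'$, define
\[
K_{T,T'}(z,w)=K_{T',T}(w,z)=-\log\big|\det\JJ_T\big(M_T(z,0),M_{T'}(w,0)\big)\big|.
\]
By Lemmas \ref{l.geom}(3) and \ref{l.Jac}, this kernel lies in $L^n(\An^2)$ for every finite $n$. It is bounded if $T\ne T'$.

\begin{theorem}\label{main}
Let $|\zeta|\le1$, $\zeta\ne-1$.
\begin{enumerate}
\item[(i)] For test functions $f_j$ and times $T_j>0$, the vector $(X_{f_j}(T_j))_{j\le n}$ converges in distribution, together with its covariance matrix, to the centered Gaussian vector with covariances
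\[
\frac1{16\pi^2}\iint\Delta f_i(z)\,\Delta f_j(w)\,K_{T_i,T_j}(z,w)\,d^2z\,d^2w .
\]
\item[(ii)] For every test function $f$ and $T,\eps>0$, there is a self-adjoint noncommutative polynomial $Q$ such that $\limsup_{N}\Var\big(X_f(T)-\Tr Q(B_T,B_T^*)\big)\le\eps$.
\end{enumerate}
\end{theorem}

Limits of centered Gaussian laws are centered Gaussian. So (ii), together with the theorem of \cite{CK} recalled in the Introduction, gives the joint convergence in Theorem \ref{t.summ}.

\subsection{Small singular values}

We may assume $q\le2$. Fix a large constant $C_1$, and then exponents
\[
0<\delta\ll\delta_1\ll\delta_2\ll\delta_3\ll1,
\]
each small enough in terms of the next. The constants in exponents such as $N^{C\delta}$ do not depend on these four numbers. Call $z$ \emph{good} if $\dd(z)\ge N^{-\delta}$, and set
\[
\eta_-=N^{-1-\delta},\qquad\ein=N^{-1+\delta_1},\qquad\eout=N^{-2C_1\delta}.
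\]
We use \eqref{e.sizes} and Lemma \ref{l.geom}(2). If $z$ is good and inside, and $\ein\le\eta\le N^{-1/2}$, then $M_T(z,\eta)$ is $(\eta,1,\Lambda)$-admissible with $\Lambda=N^{C\delta}$. For any $z$ and any $\eta\ge\eout$, the label is $(1,1,\Lambda)$-admissible. From now on $\Lambda$ has this value.

We first remove the singular values far below $1/N$.

\begin{lemma}\label{l.Wegner}
For $\varphi\in L^q(\An)$, the integral $\int\varphi\,(L_z^{\eta_-}-L_z^0)\,d^2z$ tends to $0$ in $L^2(\P)$.
\end{lemma}
\begin{proof}
Put $u_\eta=\eta\tr H^{-1}$. We first show that, for all $\eta\in(0,1]$,
\begin{equation}\label{e.Wegner}
\|u_\eta\|_{L^2(\An\times\P)}\le C\log(2/\eta).
\end{equation}
With $\tau=\tr(BR^\eta)$, It\^o's formula gives
\[
\tfrac1N\partial_T\E L_z^\eta=\E\big[u_\eta\cdot\eta\tr(B^*\tilde H^{-1}B)+\Re\big(\zeta(\tau-\tau^2)\big)\big].
\]
We compute the same derivative by scaling. Let $B^\lambda$ solve \eqref{e.SDE} with $\lambda W$ and $\lambda^2\zeta$ in place of $W$ and $\zeta$. Then $B_T^\lambda$ has the law of $B_{\lambda^2T}$. It\^o's formula gives $d\big((\partial_\lambda B^\lambda)B^{-1}\big)=B\,dW\,B^{-1}$ at $\lambda=1$, so $\partial_\lambda B^\lambda_T=\Xi B_T$ there. Hence
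\[
\tfrac TN\partial_T\E L_z^\eta=\E\,\Re\tr(\Xi BR^\eta).
\]
Since $B=Y+z$, we have $\eta\tr(B^*\tilde H^{-1}B)\ge\frac12|z|^2u_\eta-\eta$ and $BR^\eta=YR^\eta+zR^\eta$, with $\|YR^\eta\|\le1$. Therefore
\begin{equation}\label{e.W2}
\E u_\eta^2\le C\,\E\big[1+|\tr R^\eta|^2+\|\Xi\|\,(1+\|R^\eta\|_1)\big].
\end{equation}

The function $-\tr R^\eta=\frac1N\partial_zL_z^\eta$ is the Cauchy transform of a probability measure with density $\frac1\pi\eta^2\tr(H^{-1}\tilde H^{-1})\le\eta^{-2}$. Splitting the Cauchy kernel at distance $\eta^2$ gives $\int_\An|\tr R^\eta|^2\le C\log(2/\eta)$. Moreover $\|R^\eta\|_1\le\tr H^{-1/2}\le C\sum_{j\ge0}u_{2^j\eta}$, and $u_x\le1/x$. Let $\mathsf U$ be the supremum of $\|u_x\|_{L^2(\An\times\P)}$ over $x\in[\eta,1]$. Integrating \eqref{e.W2} and using Lemma \ref{l.norms}, we get $\mathsf U^2\le C(1+\mathsf U)\log(2/\eta)$. This proves \eqref{e.Wegner}.

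Now $L_z^{\eta_-}-L_z^0=2\int_0^{\eta_-}\Tr P^x\,dx/x$, where $\Tr P^x=Nxu_x$. Also $\Tr P^x\le\Tr P^{\eta_-}\prec1$ by Corollary \ref{c.rigid}. Let $q'\geq2$ be conjugate to $q$. Interpolation bounds the $L^{q'}(\An\times\P)$ norm of $\Tr P^x$ by $C_\eps N^\eps(Nx\log(2/x))^c$. Integrating in $x$ and applying H\"older's inequality proves the lemma.
\end{proof}

\begin{lemma}\label{l.out}
Uniformly over good outside points, $\Var(L_z^{\eout}-L_z^{\eta_-})\to0$.
\end{lemma}
\begin{proof}
Put $\eta_*=\eout^{1/2}$. Conjugation by $E_1-E_2$ reverses the signs of $v$ and $\eta$, and preserves $z$ and $\mathsf s$. As $v=0$ at $M_T(z,0)$, the analytic function $\mathsf s(M_T(z,\eta))$ is even in $\eta$. By \eqref{e.mart} and Lemma \ref{l.geom}(2),
\[
\E L_z^\eta=N\mathsf f(\eta^2)+O(N^{-1/2})\qquad\text{for }\eta\asymp\eta_* .
\]
Here $\mathsf f$ is bounded and holomorphic on a disk of radius $N^{-C_0\delta}$, and $C_0$ does not depend on $C_1$.

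Fix an integer $j\ge2/\delta$, and take the $j$th finite difference in the variable $\eta^2$, over the points $\eta_*^2,2\eta_*^2,\dots,(j+1)\eta_*^2$. The $j$th derivative of $x\mapsto\log(\sigma_i^2+x)$ has constant sign. So the difference of $\E L_z^\eta$ has modulus at least $c_j\E\Tr(P^{\eta_*})^j$. That of $N\mathsf f$ is at most $C_jN(\eta_*^2N^{C_0\delta})^j\le C_j/N$, since $C_1$ is large. Thus $\P(\min_i\sigma_i\le\eta_*)=O(N^{-1/2})$.

Off this event, $D=L_z^{\eout}-L_z^{\eta_-}$ equals $\sum_i\psi(\sigma_i)$. Here $\psi(\sigma)=\log\frac{\sigma^2+\eout^2}{\sigma^2+\eta_-^2}$ for $\sigma\ge\eta_*$, and we extend $\psi$ smoothly so that it is constant near $0$ and $|\psi'|\le C\eta_*$. By \eqref{e.CO}, this sum has variance $O(\eta_*^2)$. So $D$ is within $\eta_*^{1/2}$ of a constant, except with probability $O(\eta_*)$. Since $D-\E D\prec1$, the lemma follows.
\end{proof}

At inside points, the singular values of order $1/N$ contribute fluctuations of order one for each $z$. These cancel only after integration in $z$.

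\begin{proposition}\label{p.in}
Let $\mathbb G$ be the set of good inside points, and let $\varphi\in L^q(\An)$. Then
\[
\Var\int_{\mathbb G}\varphi\,(L_z^{\ein}-L_z^{\eta_-})\,d^2z\to0 .
\]
\end{proposition}

\begin{proof}
Put $\cN_z=B_T(R^{\ein}-R^{\eta_-})$ and $G_t^z=\E[\cN_z|\cF_t]$. Then $\|\cN_z\|\le C/\eta_-$. By \eqref{e.CO} and Lemma \ref{l.norms}, it suffices to show that
\begin{equation}\label{e.goal}
\int_0^T\E\Big\|\int_{\mathbb G}\varphi\,G_t^z\,d^2z\Big\|_2^2dt\to0 .
\end{equation}
Write $P,\tilde P,p_i$ for the values at $\ein$, so that $\Tr P\prec N^{\delta_1}$. Then
\begin{equation}\label{e.N}
\cN_z=-\sum_ir_i\,B\mathbf v_i\mathbf u_i^*,\qquad0\le r_i=\frac{\sigma_i(\ein^2-\eta_-^2)}{(\sigma_i^2+\eta_-^2)(\sigma_i^2+\ein^2)}\le\frac{p_i^{3/2}}{\eta_-}.
\end{equation}
We split \eqref{e.goal} at $t_1=T-u$, where $u=N^{-1+3\delta_2}$.

\paragraph*{Step 1: overlaps at distinct points.}
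We claim that
\begin{equation}\label{e.overlap}
\E\Tr(\tilde P_z\tilde P_w)\le N^{-1/4}\qquad\text{if }z,w\in\mathbb G\text{ and }\dd(z,w)\ge N^{-\delta_3}.
\end{equation}
By monotonicity we may raise $\ein$ to $\eta=N^{-2/3}$. Let $M,M'$ be the labels of $(z,\eta)$ and $(w,\eta)$. By Lemmas \ref{l.geom}(2) and \ref{l.Jac}, $\JJ=\JJ_T(M,M')$ and $\JJ'=\JJ_T(M',M)$ have inverses of norm $O(N^{2\delta_3})$. For $\theta,\theta'\in\M_2$ of norm one, let
\[
\hat Z=F_T\mat{M}{x_1\theta}{x_2\theta'}{M'} .
\]
At $x_1=x_2=0$,
\[
\partial_{x_1}\partial_{x_2}\log\det(\hat Z-\BB)=\Tr\big((\hat Z-\BB)^{-1}\partial_{x_1}\partial_{x_2}\hat Z\big)-\Tr\big(\cR(\JJ\theta)\cR'(\JJ'\theta')\big).
\]
The first term on the right is $O_\prec(N)$ by Proposition \ref{p.local}(a). By Proposition \ref{p.local}(b) and Remark \ref{r.Cauchy}, the expectation of the left side is at most $CN+N^\eps\Lambda^C/(N\eta^3)\le N^{1+C\delta}$ in modulus. This bounds the expectation of the last term.

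Now rescale $\theta$ and $\theta'$ so that $\JJ\theta=e_{12}Z_T'$ and $\JJ'\theta'=e_{12}Z_T$, where $e_{12}$ is the matrix unit. The last trace becomes $\Tr(\Gamma_{21}\Gamma_{21}')$, which is comparable to $\eta^{-2}\Tr(\tilde P_z^\eta\tilde P_w^\eta)$ by \eqref{e.blocks}. Thus $\E\Tr(\tilde P_z^\eta\tilde P_w^\eta)\le N^{-1/3+C\delta_3}$, which proves \eqref{e.overlap}.

\paragraph*{Step 2: the times $t\ge t_1$.}
By \eqref{e.N} and the Cauchy--Schwarz inequality,
\[
|\tr(\cN_z\cN_w^*)|\le\frac{\beta^2}{N\eta_-^2}\,\big(\Tr P_z\,\Tr P_w\,\Tr(\tilde P_z\tilde P_w)\big)^{1/2}.
\]
The pairs not covered by \eqref{e.overlap} have measure $O(N^{-c\delta_3})$, and for them we use $\Tr(\tilde P_z\tilde P_w)\le\Tr P_z$. By Jensen's and H\"older's inequalities, the times $t\ge t_1$ contribute to \eqref{e.goal} at most
\[
u\,\E\Big\|\int_{\mathbb G}\varphi\,\cN_z\,d^2z\Big\|_2^2\le CN^{3\delta_2+C\delta_1}\big(N^{-1/8}+N^{-c\delta_3}\big)\to0 .
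\]

\paragraph*{Step 3: the operator norm of $G_t^z$.}
Follow the characteristic of $M_T(z,\ein)$, and put $\Theta_t=C\int_0^t\|m_{t'}-\bar m_{t'}\|\,\eta_{t'}^{-1}dt'$ with $C$ large. By Proposition \ref{p.local}(a), $\Theta_T\le1$ with overwhelming probability. Let $x\in\C^{2N}$ be a unit vector. By \eqref{e.dGamma} and \eqref{e.drift}, $e^{-\Theta_t}\Re\langle x,J\Gamma_tx\rangle$ is a nonnegative supermartingale. The diagonal blocks of $J\Gamma$ are $\Gamma_{21}$ and $\Gamma_{12}$, so \eqref{e.apriori} gives
\[
\|\E[(\Gamma_T)_{12}|\cF_t]\|+\|\E[(\Gamma_T)_{21}|\cF_t]\|\le C/\eta_t+CN\,\P(\Theta_T>1|\cF_t).
\]
For unit vectors $\mathbf x,\mathbf y\in\C^N$, \eqref{e.N} and \eqref{e.blocks} give
\[
|\langle\mathbf x,\cN_z\mathbf y\rangle|\le\frac1{\eta_-}\langle\mathbf x,BPB^*\mathbf x\rangle^{1/2}\langle\mathbf y,\tilde P\mathbf y\rangle^{1/2}\le\frac{C\ein}{\eta_-}\big(\langle\mathbf x,\Gamma_{12}\mathbf x\rangle+\langle\mathbf y,\Gamma_{21}\mathbf y\rangle\big).
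\]
Hence, for each $t<T$, with overwhelming probability,
\begin{equation}\label{e.op}
\|G_t^z\|\le N^{C\delta_1}/(T-t).
\end{equation}

\paragraph*{Step 4: the trace norm of $G_t^z$.}
Let $A$ be an $\cF_{t_1}$-measurable unitary matrix with $\tr(AG^z_{t_1})=\|G^z_{t_1}\|_1$. We now follow the characteristic of $M=M_T(z,\tilde\eta)$, where $\tilde\eta=N^{-1+\delta_2}$. Thus $\rho_t=\tilde\eta+T-t$, and we define $\Theta$ as in Step 3. For $t\ge t_1$, put
\[
\mathsf X_t=\tr(A\Gamma_{12}A^*\Gamma_{21})\ge0 .
\]
Let $\tilde p_i\ge p_i$ be the eigenvalues of $P^{\tilde\eta}$. By \eqref{e.blocks}, $N\tilde\eta^2\mathsf X_T=\sum_{i,j}\tilde p_i\tilde p_j|\langle\mathbf u_j,AB\mathbf v_i\rangle|^2$. So \eqref{e.N} and the Cauchy--Schwarz inequality give
\begin{equation}\label{e.trace}
\E\|G_{t_1}^z\|_1=\E\tr(A\cN_z)\le\frac1{N\eta_-}(\E\Tr P)^{1/2}\,(N\tilde\eta^2\,\E\mathsf X_T)^{1/2}.
\end{equation}

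Set $\psi_1=\tr(\cR(E_1\otimes A)\cL)$ and $\psi_2=\tr(\cR(E_2\otimes A^*)\cL)$. When $d\mathsf X$ is computed from \eqref{e.dGamma}, the bracket term is $\Tr(\psi_1\cS[\psi_2])dt$. The terms containing $m-\bar m$ are at most $\mathsf X\,d\Theta$; to see this, diagonalize the positive matrices $A\Gamma_{12}A^*$ and $A^*\Gamma_{21}A$ and apply \eqref{e.drift}. Therefore
\begin{equation}\label{e.X}
\E[e^{-\Theta_T}\mathsf X_T]\le\E\mathsf X_{t_1}+C\int_{t_1}^T\E\|\psi_1\|\|\psi_2\|\,dt,\qquad\mathsf X_{t_1}\le\|\Gamma_{12}\|\tr\Gamma_{21}\prec\Lambda^C/u .
\end{equation}

To bound $\psi_1$, let $\chi_t(Z)=\tr(A\Gamma_t(Z)_{11})$. Its derivative in the direction $Z\xi$ is $-\Tr(\xi\psi_1)$. Diagonal $2\times2$ matrices commute with $\BB$, so $\chi_t$ is invariant under conjugation by them. Hence $\chi_t$ depends on $Z$ only through $z_1$, $z_2$ and $b_1b_2$. Since $b_1\asymp b_2\asymp\eta_t$, it follows that $\|\psi_1\|$ is at most a constant times the gradient of $\chi_t$ in the variables $(z_t,\eta_t)$.

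For $t\ge t_1$, the differential of $(a,\mu,v)\mapsto(z_t,\eta_t)$ at $M$ is within $O(N^{-1/2})$ of the one in Lemma \ref{l.geom}(2). Its inverse therefore has norm at most $\Lambda^C$. Differentiating Proposition \ref{p.local}(c) in $M$, we obtain
\[
\|\psi_1\|\le\Lambda^C\|\nabla_M(\chi_t\circ F_t)\|\le\Lambda^C\|\nabla_M(\chi_{t_1}\circ F_{t_1})\|+O_\prec\Big(\frac{\Lambda^C}{N\rho_t^2}\Big)\prec\Lambda^C\Big(\frac1u+\frac1{N\rho_t^2}\Big).
\]
The last step bounds the gradient at time $t_1$ by $C\|\cL\|_2\|\cR\|_2$. The same bound holds for $\psi_2$, with $\tr(A^*\Gamma_{22})$ in place of $\chi_t$. Now \eqref{e.X} yields
\[
N\tilde\eta^2\,\E\mathsf X_T\le N^{C\delta}\Big(\frac{N\tilde\eta^2}u+\frac1{N\tilde\eta}\Big)=2N^{C\delta-\delta_2}.
\]
By \eqref{e.trace} and Jensen's inequality, $\E\|G_t^z\|_1\le N^{C\delta_1-\delta_2/2}$ for all $t\le t_1$.

\paragraph*{Step 5: the times $t\le t_1$.}
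Combine Step 4 with \eqref{e.op} and $\|G\|_2^2\le\|G\|\,\|G\|_1$. This gives
\[
\int_0^{t_1}\E\|G_t^z\|_2^2\,dt\le CN^{C\delta_1-\delta_2/2}\log N\to0,
\]
uniformly on $\mathbb G$. Together with Step 2, this proves \eqref{e.goal}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\paragraph*{Step 1: reduction to a martingale.}
Fix $f$ and $T$, and start from \eqref{e.Girko}. Each of the following changes produces an error that tends to $0$ in $L^2(\P)$.

By Lemma \ref{l.Wegner}, we may replace $L_z^0$ by $L_z^{\eta_-}$. The points that are not good have measure $O(N^{-c\delta})$, so Corollary \ref{c.rigid} and H\"older's inequality allow us to discard them. By Lemma \ref{l.out} and Proposition \ref{p.in}, we may then raise $\eta_-$ to $\eta(z)$, where $\eta(z)=\ein$ inside and $\eta(z)=\eout$ outside. Finally, the labels $M_T(z,\eta(z))$ are all $(\ein,1,\Lambda)$-admissible, so \eqref{e.mart} applies with error $O_\prec(N^{C\delta-\delta_1})$. Write $\cM^{z,T}$ for the corresponding martingale, stopped at time $T$. We have shown that
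\begin{equation}\label{e.red}
X_f(T)-\int_{\text{good}}\varphi(z)\,\cM_T^{z,T}\,d^2z\to0\qquad\text{in }L^2(\P).
\end{equation}
Moreover $\cM_T^{z,T}\prec1$ by Corollary \ref{c.rigid}. The Burkholder--Davis--Gundy inequality then gives $\langle\cM^{z,T}\rangle_T\prec1$.

\paragraph*{Step 2: the brackets.}
Consider two such martingales, with times $T\le T'$ and weights $\varphi,\varphi'$. If $T=T'$, discard the pairs with $\dd(z,w)<N^{-\delta}$. They have measure $O(N^{-c\delta})$ and brackets $O_\prec(1)$, so their contribution vanishes.

For the remaining pairs, the labels are within $N^{-10\delta}$ of their values at $\eta=0$, by Lemma \ref{l.geom}(2) and the choice of $C_1$. Lemma \ref{l.Jac} then shows that $\inf_t\varsigma_t\ge cN^{-2\delta}$, and that $-\log|\det\JJ_T|=K_{T,T'}(z,w)+o(1)$ uniformly. Now apply Lemma \ref{l.bracket}. The terms $\mathsf b$ and $\mathsf b'$ disappear in the limit, because $\int\varphi=\int\varphi'=0$. So the bracket of the two integrals in \eqref{e.red} converges in $L^1(\P)$ to
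\[
\iint\varphi(z)\,\varphi'(w)\,K_{T,T'}(z,w)\,d^2z\,d^2w .
\]
A sequence of continuous martingales whose terminal brackets converge in probability to a constant is asymptotically Gaussian, by the Dambis--Dubins--Schwarz theorem. Applied to linear combinations, this proves (i).

\paragraph*{Step 3: approximation by polynomials.}
For fixed $\eta\in(0,1]$, let $X^\eta=\int\varphi\,(L_z^\eta-\E L_z^\eta)\,d^2z$. The labels $M_T(z,\eta)$ are $(1,1,C/\eta)$-admissible. As in Step 2, $\E[X^\eta X^\eta]$ and $\E[X^\eta X_f(T)]$ converge as $N\to\infty$. The limits are the same double integral, with $M_T(\cdot,\eta)$ in place of $M_T(\cdot,0)$ in both variables or in one.

By Lemma \ref{l.Jac}, these kernels are $O(\log(2/\eta))$. By Lemmas \ref{l.geom} and \ref{l.Jac}, they are within $C\eta^c$ of $K_{T,T}$, outside a set of measure $C\eta^c$. They therefore converge to $K_{T,T}$ in every $L^n(\An^2)$ as $\eta\to0$, and
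\[
\lim_{\eta\to0}\lim_{N\to\infty}\E|X_f(T)-X^\eta|^2=0 .
\]
For fixed $\eta$, approximate $\log(x+\eta^2)$ in $C^1[0,C]$ by a real polynomial $\pi$, with $C$ large. Put $Q(B,B^*)=\int\varphi(z)\,\pi(Y^*Y)\,d^2z$. By \eqref{e.CO} and Lemma \ref{l.norms}, $\limsup_N\Var(X^\eta-\Tr Q)$ can be made arbitrarily small. This proves (ii). \hfill$\square$

\section{Study of the covariance}\label{s.cov}

\begin{proof}[Proof of Lemma \ref{l.Jac}]
First suppose that $\eta,\eta'>0$. Keep the labels fixed and let $N\to\infty$, so that the error in \eqref{e.two} vanishes. By \eqref{e.apriori}, \eqref{e.sizes} and Proposition \ref{p.local}(a),
\[
\limsup_N\E\big[\|\cR\|_2^2+\|\BB\cR\|_2^2\big]\le Cv/\eta_t,
\]
and similarly for $M'$. So \eqref{e.two} and the Cauchy--Schwarz inequality give
\[
\varsigma_t\ge c\Big(\frac{\eta_t}{v}\,\frac{\eta_t'}{v'}\Big)^{1/2}\ge c\sqrt{(T-t)(T-t+\lambda)},\qquad\lambda=T'-T+\eta' .
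\]
By continuity, the final bound holds for all labels.

The function $\varsigma_t$ is Lipschitz in $t$. Combining $\varsigma_t\ge c(T-t)$ with $\varsigma_t\ge\varsigma_T-C(T-t)$ gives $\varsigma_t\ge c\varsigma_T$. Next take $t=T-c_1\lambda$ with $c_1$ small. This gives $\varsigma_T\ge(c\sqrt{c_1}-Cc_1)\lambda\ge c'\lambda$, which proves the first claim.

Now let $T=T'$ and $\eta=\eta'=0$. Then $Z_T=\diag(z,1/\bar z)$ and $\Phi_T(M)=\diag(y,1/\bar y)$. We compute the determinant of $\xi\mapsto\JJ_T(M\xi-\xi M')$. Observe that
\[
\mat{M}{M\xi-\xi M'}{0}{M'}=\mat{1}{-\xi}{0}{1}\mat{M}{0}{0}{M'}\mat{1}{\xi}{0}{1}.
\]
If $\xi$ is diagonal, the conjugating matrix commutes with $E_1$ and $E_2$. So the conjugation commutes with $F_T$, and the image of $\xi$ is
\[
Z_T\xi-\xi Z_T'=\diag\big((z-w)\xi_{11},\,(1/\bar z-1/\bar w)\xi_{22}\big).
\]
For general $\xi$, the conjugation still commutes with $\Phi_T$. The upper right block of $e^{T\cD[\,\cdot\,]}$ is diagonal. So the image of $\xi$ is
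\[
\big(\Phi_T(M)\xi-\xi\Phi_T(M')\big)e^{T\cD[M']}+\text{a diagonal matrix}.
\]
The map is thus block triangular. Since $|\det e^{T\cD[M']}|=1$, its determinant has modulus
\[
|z-w|\,|1/\bar z-1/\bar w|\,|y-1/\overline{y'}|\,|1/\bar y-y'| .
\]
The eigenvalues of $\xi\mapsto M\xi-\xi M'$ are the four differences between $\{g,-\bar g\}$ and $\{g',-\overline{g'}\}$. This gives \eqref{e.det}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.cov}]
By Lemma \ref{l.geom}(2), the representations of $z$ in the Introduction correspond to the labels of $(z,0)$. The parameter used there is the label's $g$ at inside points, and $\gamma\in\{g,-\bar g\}$ at outside points. In both cases $\Phi_T$ sends it to $y$. The product $|g-g'|\,|g+\overline{g'}|$ is unchanged when $g$ is replaced by $-\bar g$, and it is nonzero for almost every pair. So by \eqref{e.det}, $K_{T,T}$ is the kernel of Theorem \ref{t.cov} plus $\log|zy|+\log|wy'|$. These two terms integrate to zero against $\Delta f_1(z)\Delta f_2(w)$.
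\end{proof}

\appendix

\section{Appendix. The Geometry of Labels}\label{s.app}

We prove Lemma \ref{l.geom}. The only probabilistic input is Proposition \ref{p.local}(a), whose proof does not use that lemma.

\paragraph*{Part (1).}
Fix $z$ and $\eta>0$. For any $\gamma\in\C$, the equations \eqref{e.zeta} and $\det V=1$ determine $e^{i\phi}$ and $V$. They hence determine $\ell>0$ and $\alpha\in(0,\pi)$. Let $g=\Phi_T^{-1}(e^{\ell+i\phi})$. The map $\gamma\mapsto\Re g\cos\alpha+i\Im g$ is continuous and bounded. By Brouwer's theorem it has a fixed point, and this gives a label.

A label of $(z,\eta)$ is determined by its entry $\gamma$, as we have just seen. By Proposition \ref{p.local}(a), $\gamma=\lim_N\E\tr(\frac12-B_TR^\eta)$. So the label is unique. Continuity follows from uniqueness and compactness.

\paragraph*{Part (2).}
Letting $\eta\to0$ along a subsequence gives a label of $(z,0)$. Put $\omega=(g^2-\frac14)^{-1}$, so that $(\log\Phi_T)'=-(T+\omega)$. From $|g\pm\frac12|^2=|g|^2+\frac14\pm h$ we get
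\begin{equation}\label{e.Omega}
\Omega_T=\{h>0,\ |g|^2+\tfrac14<h\coth(Th)\}.
\end{equation}
On the closure of this set, $|g^2-\frac14|^2=(|g|^2+\frac14)^2-h^2\le h^2/\sinh^2(Th)$. Therefore
\begin{equation}\label{e.omega}
|\omega|\ge T+T^3h^2/6 .
\end{equation}
The map $(a,\mu,v)\mapsto(\log z,s)$ is real analytic near the compact set of labels. We bound its Jacobian from below when $\eta=0<\dd$.

At an outside point, $v=0$ and $z=\Phi_T(\gamma)e^{T\kappa\gamma}$. Here $\partial_vs=\sinh\ell/h$, while $s$ vanishes for all $\gamma$. Also $\partial_\gamma\log z=T\zeta-(\gamma^2-\frac14)^{-1}$, which has modulus at least $T^3h^2/6$ by \eqref{e.omega}. The Jacobian is thus at least $ch^3\ell\ge c\ell^4$.

At an inside point, use the coordinates $(a,\ell,\phi)$. This change of variables has Jacobian $\frac vh|T+\omega|^2$. At $\ell=0$ we have $\partial_\ell s=v/h$ and $\partial_as=\partial_\phi s=0$. Moreover $\log z=i\phi+T\kappa(a+i\mu)$, with $\partial_\phi\mu=-\Re(T+\omega)^{-1}$. Since $|\kappa-1|\le1$, we have $\Re\kappa\ge\frac12|\kappa|^2$. So the Jacobian of $(a,\phi)\mapsto\log z$ is
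\[
T\Big(\Re\kappa-|\kappa|^2\,\Re\frac T{T+\omega}\Big)\ge T|\kappa|^2\,\frac{|\omega|^2-T^2}{2|T+\omega|^2}.
\]
By \eqref{e.omega}, the product of these three factors is at least $cv^2$.

In both cases the inverse differential has norm at most $C\dd^{-C}$. The analytic inverse function theorem gives a bounded holomorphic solution $\eta\mapsto M$ on $\{|\eta|<c\dd^C\}$. For small real $\eta>0$, one of $\ell$ and $v$ is positive by continuity. Then so is the other, because $s=v\sinh\ell/h>0$. The solution is therefore a label, and it equals $M_T(z,\eta)$ by part (1). This also shows that $(z,0)$ has at most one label with $\dd>0$. The points having a label with $\dd=0$ form a null set, by the proof of part (3).

\paragraph*{Part (3).}
Regard $g$ as a function of $\ell+i\phi$. Its derivative is at most $Ch^{-2}$ by \eqref{e.omega}, and at most $h/\ell$ by the Schwarz--Pick lemma. It is thus at most $C\ell^{-2/3}$. Integrating, we find that $g$ is H\"older continuous with exponent $\frac13$, up to $\ell=0$.

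Suppose that a label of $(z,0)$ has $\dd\le\eps$. Then $z$ lies within $C\eps^{1/3}$ of the image of $\partial\Omega_T\cup(-\partial\Omega_T)$ under $\gamma\mapsto\Phi_T(\gamma)e^{T\kappa\gamma}$. By \eqref{e.Omega}, $\partial\Omega_T$ consists of at most one segment and finitely many monotone graphs. So this image has finite length, and its neighborhood has area $O(\eps^{1/3})$.

Finally, if $y(z)$ is confined to a disk of radius $\eps$, then $g$ is confined to a disk of radius $C\eps^{1/3}$. So $z=ye^{T\kappa(a+i\mu)}$ lies within $C\eps^{1/3}$ of a spiral arc of bounded length. If $\dd(z,w)\le\eps$, then either $|z-w|\le\sqrt\eps$ or $|y(z)-1/\overline{y(w)}|\le C\sqrt\eps$. The bound for pairs follows. \hfill$\square$

\end{document}
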